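\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\bd}{\partial}

\begin{document}
\title[Fibered knots with positive monodromy]{Fibered knots of genus at least two with fractional Dehn twist coefficient greater than one have positive monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K.~Honda, W.~Kazez and G.~Mati\'c proved that an open book with connected binding and pseudo-Anosov monodromy supports a weakly fillable contact structure if its fractional Dehn twist coefficient is at least one. We prove that, when the genus is at least two, such a monodromy is a product of positive Dehn twists, and that the same holds for every monodromy whose coefficient is greater than one. In particular the contact structure is Stein fillable. The conditions on the genus, the binding and the coefficient are all sharp. We also determine, up to an additive error of two, the least number of negative Dehn twists needed to write an arbitrary monodromy of genus at least two with connected binding.
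\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact, connected, oriented surface with boundary, and let $h$ be a mapping class of $S$ which fixes $\bd S$ pointwise. Filling in the boundary tori of the mapping torus of $h$ gives a closed $3$-manifold with an {\it open book decomposition} $(S,h)$. Its {\it binding} is $\bd S$ and its {\it monodromy} is $h$. When $\bd S$ is connected, the binding is a {\it fibered knot}. We call $h$, and also the open book, {\it positive} if $h$ is a product of positive (right-handed) Dehn twists.

By the work of A.~Loi and R.~Piergallini~\cite{lp}, S.~Akbulut and B.~Ozbagci~\cite{ao} and E.~Giroux~\cite{giroux}, a contact $3$-manifold is Stein fillable exactly when it is supported by some positive open book. M.~Ishikawa~\cite{ishikawa} showed that positive open books are plentiful: every link in a Stein fillable $3$-manifold is contained in the binding of one. He also proposed to measure the failure of positivity by the least number of negative Dehn twists in a monodromy. These results construct open books. They do not tell us whether a given open book is positive, or how many negative twists it needs. Even Stein fillability of the supported contact structure does not imply positivity~\cite{bev,wand}.

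The basic necessary condition is due to K.~Honda, W.~Kazez and G.~Mati\'c~\cite{hkm1}. A positive mapping class is {\it right-veering}, which means that it sends no properly embedded arc strictly to the left at its initial point. Suppose that $\bd S$ is connected, and let $\delta$ be the positive Dehn twist about $\bd S$. The amount by which $h$ veers to the right is measured by a rational number $c(h)$, the {\it fractional Dehn twist coefficient}, normalized so that $c(\delta)=1$. In~\cite{hkm2} it is proved that if $h$ is pseudo-Anosov and $c(h)\geq 1$, then the supported contact structure is a perturbation of a taut foliation, and is therefore weakly symplectically fillable. The same paper shows that in genus one no lower bound on $c(h)$ implies positivity.

We prove that the situation in higher genus is the opposite one.

\begin{thm}\label{mainthm}
Let $S$ have genus $g\geq 2$ and connected boundary, and let $h$ be a mapping class of $S$ such that $\delta h^{-1}$ is not right-veering. This holds in particular if
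\begin{itemize}
\item[(a)] $c(h)>1$, or
\item[(b)] $c(h)=1$ and $h$ is pseudo-Anosov.
\end{itemize}
Then $h$ is a product of positive Dehn twists about nonseparating curves, and the number of factors can be made arbitrarily large. Consequently the contact structure supported by $(S,h)$ is Stein fillable, and it has Stein fillings of arbitrarily large Euler characteristic.
\end{thm}

Thus positivity can be certified by the image of a single arc. To my knowledge, no lower bound on $c(h)$, even one depending on $g$, was known to imply positivity or Stein fillability. The theorem is sharp in three respects. In every genus $g\geq 2$ there are nonpositive classes with $c(h)=1$. In genus one, and also when the binding is disconnected, there are nonpositive classes with arbitrarily large coefficients.

We state three consequences, for $S$ as in the theorem. The first concerns the count proposed in~\cite{ishikawa}, taken for a fixed open book. Let $n(h)$ be the least number of negative factors in an expression of $h$ as a product of positive and negative Dehn twists. By the theorem, $n(h)=0$ when $c(h)>1$.

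\begin{cor}\label{cor_neg}
If $c(h)\leq 1$, then $-c(h)\leq n(h)\leq 2-c(h)$.
\end{cor}

The second says that for pseudo-Anosov classes the necessary condition of~\cite{hkm1} becomes sufficient after passing to a bounded power.

\begin{cor}\label{cor_pow}
A pseudo-Anosov class $h$ is right-veering if and only if $h^n$ is positive for some $n\geq 1$. In that case $h^n$ is positive for every $n\geq 4g-2$.
\end{cor}

The third says that half of all monodromies are positive.

\begin{cor}\label{cor_random}
Fix a finite symmetric generating set of the mapping class group of $S$. The probability that a random word of length $n$ represents a positive class tends to $1/2$ as $n\to\infty$.
\end{cor}

The proof has two parts. In the first we show that a nonseparating arc can be carried by positive twists to any nonseparating arc which lies wholly to its right, however complicated the second arc is (Proposition~\ref{transport}). This reduces $h$ to a class which fixes an arc. The statement resembles the geometric description of the Dehornoy order on braids~\cite{fgrrw}. Its proof starts from the monotone sequences of arcs of~\cite{hkm1}, and the main new step is Lemma~\ref{crossing}. In the second part we write down a word of twelve positive twists which remains positive after multiplication by any class fixing that arc (Proposition~\ref{absorb}). Here we adapt the conjugation device by which arbitrarily long positive factorizations were found in~\cite{bkm,bv,dkp,bmv}. The constant $1$ in the theorem comes from estimating how far this word moves the arc.

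The paper has the following plan. Section~2 describes the order on arcs. Section~3 is about moving arcs by positive twists, and Section~4 is about the word of twelve twists. The theorem and its corollaries are proved in Section~5. Section~6 contains the examples which show sharpness, and a conjecture for disconnected bindings.

\section{Arcs and their ends}

Until the end of Section~5, $S$ has genus $g\geq 2$ and connected boundary. Let $G$ be its mapping class group, with products read from right to left. Let $t_a$ be the positive Dehn twist about a curve $a$, and let $G^+$ be the monoid of positive classes, including the identity. We use the change of coordinates principle, the braid and chain relations, and generation by Dehn twists, as presented in~\cite{fm}. By the chain relations, $G^+$ is generated by the twists about nonseparating curves.

Write $f\leq h$ if $hf^{-1}\in G^+$. Since $G^+$ is invariant under conjugation, this relation is preserved by multiplication on either side. In particular, deleting letters from a positive word gives a smaller element.

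Identify the interior of $S$ with a quotient of the upper half-plane $\Hy$ of finite area, in such a way that $\infty$ is a cusp whose stabilizer is generated by $z\mapsto z+1$. An element of $G$ has a preferred lift to the universal cover of $S$, namely the one which fixes pointwise the boundary component corresponding to $\infty$. This gives the Nielsen--Thurston action of $G$ on $\R=\bd\Hy\setminus\{\infty\}$ by increasing homeomorphisms. We choose the direction of $\R$ so that the central element $\delta$ acts by $x\mapsto x+1$. The fractional Dehn twist coefficient is the translation number
\[
   c(h)=\lim_{n\to\infty}\frac{h^n(x)-x}{n},
\]
see~\cite{malyutin,ik}. It is a homogeneous quasimorphism, and $c(\delta h)=c(h)+1$.

By an {\it arc} we mean an essential properly embedded arc in $S$, up to isotopies in which the endpoints may slide along $\bd S$. Each arc is represented by a unique simple geodesic from the cusp to itself. Arcs which are called disjoint are understood to be distinct.

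\begin{dfn}
A point $x\in\R$ is an {\it end} of the arc $\alpha$ if the vertical line over $x$ projects onto $\alpha$. We then write $\alpha=\alpha_x$. The end $x$ is {\it nonseparating} if $\alpha_x$ is nonseparating.
\end{dfn}

The ends of an arc form two orbits of $x\mapsto x+1$, one for each orientation of the arc. Suppose that $h$ fixes an end of $\alpha$. Then $h$ preserves $\alpha$ as an oriented arc, so $h=\delta^kf$, where $f$ is represented by a diffeomorphism fixing $\alpha$ pointwise. Such an $f$ fixes all ends of $\alpha$, and hence $k=0$. Therefore all ends of $\alpha$ have the same stabilizer $G_\alpha$, which consists of the classes supported in the complement of $\alpha$.

In this language, $h$ is right-veering if and only if $h(x)\geq x$ for every end $x$. A curve $a$ which is not parallel to $\bd S$ misses some arc, so $t_a$ has a fixed point in $\R$. Since positive twists are right-veering, we have
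\begin{equation}\label{twistbound}
   x\leq t_a(x)\leq x+1
\end{equation}
for every curve $a$ and every end $x$.

The ends of a finite family of disjoint arcs cut $\R$ into open intervals, and their endpoints cut $\bd S$ into segments. Modulo $\Z$, the intervals correspond to the segments, in the same cyclic order. We refer to a segment by the name of a corresponding interval. An arc disjoint from the family has as many ends in such an interval as it has endpoints on the segment.

Two disjoint arcs $\alpha$ and $\beta$ are {\it linked} if their ends alternate. In that case both are nonseparating, and cutting $S$ along $\alpha\cup\beta$ gives a connected surface of genus $g-1$ with one boundary circle. If $\alpha$ and $\beta$ are disjoint and not linked, the cut surface has three boundary circles. The circle $B_\alpha$ consists of one side of $\alpha$ and one segment, the circle $B_\beta$ consists of one side of $\beta$ and one segment, and the circle $B_{\alpha\beta}$ consists of the two remaining sides and the two remaining segments.

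\begin{lemma}\label{circles}
If $\alpha$ and $\beta$ are disjoint, nonseparating and not linked, then $B_\alpha$ and $B_\beta$ lie in the same component of the cut surface.
\end{lemma}

\begin{proof}
Otherwise one of them, say $B_\alpha$, is the whole boundary of its component. Then $\alpha$ separates $S$.
\end{proof}

We call two ends $x<y$ {\it adjacent} if $\alpha_x$ and $\alpha_y$ are disjoint or equal, and neither has an end in $(x,y)$. Part~(1) of the next lemma is essentially due to Honda, Kazez and Mati\'c~\cite{hkm1}.

\begin{lemma}\label{path}
Let $x<y$ be ends.
\begin{itemize}
\item[(1)] There are ends $x=x_0<x_1<\dots<x_n=y$ such that consecutive ones are adjacent.
\item[(2)] The interval $[x,y]$ contains a nonseparating end.
\item[(3)] If $x$ and $y$ are nonseparating, then all the $x_i$ in {\rm (1)} can be chosen nonseparating.
\end{itemize}
\end{lemma}

\begin{proof}
In (1) and (3) it is enough to make consecutive arcs disjoint or equal. Indeed, between two consecutive terms we can then insert all the intervening ends of their two arcs.

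We prove (1) by induction on the number of intersection points of the geodesics $\alpha_x$ and $\alpha_y$. Suppose that they cross. Descend the vertical line over $y$, and let $\ell$ be the first lift of $\alpha_x$ which it meets. This is a semicircle with endpoints $u<y<v$. Since $\alpha_x$ is simple, $\ell$ does not cross the vertical line over $x$, so $x\leq u$. Consider the path which descends to $\ell$ and then follows $\ell$ to $u$. Its projection consists of the part of $\alpha_y$ before the first crossing, followed by a part of $\alpha_x$. So the projection is embedded, and $u$ is an end. A small push makes this projection disjoint from $\alpha_x$, and leaves it with fewer crossings with $\alpha_y$ than $\alpha_x$ has. Hence $\alpha_u\neq\alpha_x$ and $x<u<y$. Now apply the inductive hypothesis to $u$ and $y$.

Take a sequence as in (1). For each $i<n$ we choose a nonseparating end $m_i\in[x_i,x_{i+1}]$ whose arc crosses neither $\alpha_{x_i}$ nor $\alpha_{x_{i+1}}$. If one of $x_i$ and $x_{i+1}$ is nonseparating, we take it. Otherwise cut $S$ along their arcs. The piece containing the segment $(x_i,x_{i+1})$ has connected boundary and is not a disk. It therefore contains a nonseparating arc with both endpoints on that segment, and this provides $m_i$. In particular (2) holds.

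Suppose that $0<i<n$ and that $\alpha_{x_i}$ separates. Then $x_i$ is the only end of $\alpha_{x_i}$ in $[m_{i-1},m_i]$. So $\alpha_{m_{i-1}}$ and $\alpha_{m_i}$ lie on opposite sides of $\alpha_{x_i}$, and they are disjoint. Hence the points $m_i$, together with those $x_i$ which are nonseparating, form a sequence in which consecutive arcs are disjoint or equal. This proves (3).
\end{proof}

Let $\alpha$ be a nonseparating arc, and let $Z_\alpha$ be $S$ cut along $\alpha$. This surface has genus $g-1\geq 1$ and two boundary circles, each containing one segment of $\bd S$. Let $d$ and $e$ be curves in $Z_\alpha$ parallel to these circles. They are nonseparating in $S$. Put
\[
   \tau_\alpha:=t_dt_e .
\]
This element is central in $G_\alpha$.

\begin{lemma}\label{cofinal}
\begin{itemize}
\item[(1)] If $a$ is a nonseparating curve of $Z_\alpha$, then $t_a^4\leq\tau_\alpha$.
\item[(2)] If $f\in G_\alpha$, then $\tau_\alpha^Nf\in G^+$ for all sufficiently large $N$.
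\end{itemize}
\end{lemma}

\begin{proof}
Extend $a=a_1$ to a chain $a_1,\dots,a_{2g-1}$ whose regular neighborhood is bounded by $d$ and $e$. The chain relation reads $\tau_\alpha=(t_{a_1}\cdots t_{a_{2g-1}})^{2g}$. Since $2g\geq 4$, deleting letters gives (1).

The group $G_\alpha$ is generated by $t_d$, $t_e$ and the twists about nonseparating curves of $Z_\alpha$. Each of these generators $t$ satisfies $1\leq t\leq\tau_\alpha$. So if $f$ is a word in them with at most $N$ negative letters, then $f\geq\tau_\alpha^{-N}$.
\end{proof}

\section{Moving spans by positive Dehn twists}

\begin{dfn}
A {\it span} is an interval $[p,q]$ such that $p<q$ are consecutive ends of one nonseparating arc. Two spans $I=[p,q]$ and $J=[p',q']$ form a {\it linked pair} $(I,J)$ if their arcs are disjoint and
\[
   p<p'<q<q'<p+1 .
\]
For spans $I$ and $J$ we write $I\to J$ if $w(I)=J$ for some $w\in G^+$.
\end{dfn}

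The relation $\to$ is transitive. It is also invariant under $G$, because $G^+$ is invariant under conjugation. A span is determined, up to a power of $\delta$, by an oriented nonseparating arc. Hence $G$ acts transitively on spans, and the stabilizer of a span with arc $\alpha$ is $G_\alpha$. The arcs linked with $\alpha$ are the arcs of $Z_\alpha$ which join its two segments, and $G_\alpha$ permutes these transitively. Hence $G$ also acts transitively on linked pairs.

The aim of this section is the following result.

\begin{prop}\label{transport}
If $I=[p,q]$ and $J=[p',q']$ are spans with $q<p'$, then $I\to J$.
\end{prop}

We begin with two cases in which the arcs are disjoint.

\begin{lemma}\label{linked}
Let $I$ be a span, and let $b$ be a curve which meets its arc transversely in one point. Then $(I,t_b(I))$ is a linked pair. Every linked pair is of this form.
\end{lemma}

\begin{proof}
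Let $I=[p,q]$ have arc $\alpha$. The arc $t_b(\alpha)$ follows $\alpha$, turns right, runs once around $b$, and continues along $\alpha$. Push its first part to the right of $\alpha$ and its last part to the left. It becomes disjoint from $\alpha$ and joins the two segments of $Z_\alpha$. So it is linked with $\alpha$.

By~\eqref{twistbound} we have $t_b(p)>p$. If $t_b(p)>q$, then $t_b(q)>p+1$, since the ends of the two arcs alternate. This gives $t_b^2(p)>p+1$, which is impossible because $t_b$ has a fixed point in $[p,p+1]$. Therefore $p<t_b(p)<q<t_b(q)<p+1$. The last assertion follows from the transitivity of $G$ on linked pairs.
\end{proof}

\begin{lemma}\label{swap}
Let $I=[p,q]$ and $J$ be spans with disjoint arcs, and suppose that $J\subset(q,p+1)$. Then $I\to J$.
\end{lemma}

\begin{proof}
Write $J=[p',q']$. The two arcs are not linked. By Lemma~\ref{circles}, there is a third arc, disjoint from both, which joins the segment $(p,q)$ to the segment $(p',q')$. It gives a span $K$ with one endpoint in each of these intervals. Both $(I,K)$ and $(K,J)$ are linked pairs, so $I\to K\to J$ by Lemma~\ref{linked}.
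\end{proof}

Next we show how to carry a span past an end. Let $x$ be a nonseparating end, and let $x^-<x<x^+$ be three consecutive ends of $\alpha=\alpha_x$, so that $x^+=x^-+1$. Consider the spans whose arc is disjoint from $\alpha$ and does not separate $Z_\alpha$. Let $L(x)$ be the set of those contained in $(x^-,x)$, and let $R(x)$ be the set of those contained in $(x,x^+)$. A member of either set is the same thing as a nonseparating arc of $Z_\alpha$ with both endpoints on the relevant segment. By the change of coordinates principle, $G_\alpha$ acts transitively on $L(x)$ and on $R(x)$.

\begin{lemma}\label{crossing}
If $K\in L(x)$ and $K'\in R(x)$, then $K\to K'$.
\end{lemma}

\begin{proof}
Name the curves $d$ and $e$ so that $d$ is parallel to the boundary circle of $Z_\alpha$ containing the segment $(x^-,x)$. The arcs of the members of $L(x)$ miss $e$, and those of the members of $R(x)$ miss $d$. Hence $t_e$ fixes every member of $L(x)$, and $t_d$ fixes every member of $R(x)$.

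Choose a nonseparating curve $a$ of $Z_\alpha$. In the connected surface $Z_\alpha\setminus a$, join the two segments to the two sides of $a$ by disjoint paths. Going out along one path, around a parallel copy of $a$, and back, we obtain a nonseparating arc of $Z_\alpha$. The two paths give in this way spans $K_0\in L(x)$ and $K_0'\in R(x)$ with disjoint arcs. By Lemma~\ref{swap}, $K_0\to K_0'$. Applying $t_d^Nt_e^{-N}$ to this relation, we get
\begin{equation}\label{twisted}
   \tau_\alpha^N(K_0)\to\tau_\alpha^{-N}(K_0')\qquad\text{for every }N.
\end{equation}

Choose $f,f'\in G_\alpha$ with $f(K)=K_0$ and $f'(K_0')=K'$. By Lemma~\ref{cofinal}, both $\tau_\alpha^Nf$ and $\tau_\alpha^Nf'$ are positive for large $N$. The first sends $K$ to $\tau_\alpha^N(K_0)$. The second sends $\tau_\alpha^{-N}(K_0')$ to $K'$, since $\tau_\alpha$ is central in $G_\alpha$. Together with~\eqref{twisted} this gives $K\to K'$.
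\end{proof}

\begin{lemma}\label{between}
If $x<y$ are adjacent nonseparating ends, then $R(x)\cap L(y)$ is not empty.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_x$ and $\beta=\alpha_y$. Cut $S$ along $\alpha\cup\beta$, and let $Y$ be the component containing the segment $(x,y)$. We need an arc $\kappa$ in $Y$, with both endpoints on this segment, which separates neither $Z_\alpha$ nor $Z_\beta$.

If $Y$ has positive genus, take a nonseparating arc of $Y$. This covers the case $\alpha=\beta$ and the case of linked arcs. In the other cases the segment lies on $B_{\alpha\beta}$. If the cut surface is disconnected, then $\bd Y=B_{\alpha\beta}$ by Lemma~\ref{circles}. Since $\alpha\neq\beta$, the surface $Y$ is not a disk, so again it has positive genus.

It remains to treat unlinked arcs for which the cut surface is connected. Let $\kappa$ start on the segment $(x,y)$, run parallel to the rest of $B_{\alpha\beta}$, and return to the segment. Thus it follows $\beta$, then a segment of $\bd S$, and then $\alpha$. Sliding its endpoints along $\bd Z_\alpha$ turns it into $\beta$, which does not separate $Z_\alpha$. In the same way it does not separate $Z_\beta$.
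\end{proof}

\begin{proof}[Proof of Proposition~\ref{transport}]
By Lemma~\ref{path}, there are nonseparating ends $q=x_0<\dots<x_n=p'$ such that consecutive ones are adjacent. By Lemma~\ref{between}, we can choose $K_i\in R(x_i)\cap L(x_{i+1})$ for $0\leq i<n$. Lemma~\ref{crossing} gives $K_{i-1}\to K_i$ for $0<i<n$.

The span $K_0$ lies in $(q,p+1)$, and its arc is disjoint from that of $I$. The span $K_{n-1}$ lies in $(q'-1,p')$, and its arc is disjoint from that of $J$. So Lemma~\ref{swap} gives $I\to K_0$ and $K_{n-1}\to J$.
\end{proof}

We also need to know that linked pairs occur between any two nonseparating ends.

\begin{lemma}\label{dense}
If $x<y$ are nonseparating ends, then $(x,y)$ contains both spans of some linked pair.
\end{lemma}

\begin{proof}
By Lemmas~\ref{path} and~\ref{between}, $(x,y)$ contains a span $[u,v]$. Let $\kappa$ be its arc. Since $Z_\kappa$ has positive genus, it contains two disjoint arcs whose four endpoints alternate along the segment $(u,v)$. Their ends in $(u,v)$ give the linked pair.
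\end{proof}

\section{A word which absorbs negative Dehn twists}

In Lemma~\ref{cofinal} the exponent $N$ depends on $f$. We now find one element which works for all $f\in G_\alpha$ at once.

\begin{prop}\label{absorb}
Let $I=[p,q]$ and $J=[p',q']$ form a linked pair, and let $\alpha$ be the arc of $I$. Then there is $\psi\in G^+$ such that
\begin{itemize}
\item[(1)] $\psi\geq\tau_\alpha^k$ for every $k\geq 0$;
\item[(2)] $\psi(q)<q'+1$.
\end{itemize}
\end{prop}

\begin{proof}
The statement is invariant under conjugation, and $G$ is transitive on linked pairs. So we may fix $I$ and choose $J$ at the end.

Let $b$ be a curve which meets each of $\alpha$, $d$ and $e$ once. Cutting $Z_\alpha$ along $b\cap Z_\alpha$ gives a surface of genus $g-1\geq 1$ with connected boundary. In this surface choose a nonseparating curve $a'$, and an embedded path which joins the two copies of a point of $b$ and crosses $a'$ once. The path closes up to a curve $a$ of $Z_\alpha$, which is nonseparating in $Z_\alpha$. We take $a$ and $a'$ disjoint from $d$ and $e$. Then $(a',a,b,d)$ and $(a',a,b,e)$ are both chains. Define
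\begin{equation}\label{psi}
   \psi:=(t_{a'}t_at_bt_e)\,(t_at_{a'}t_bt_a)\,(t_dt_bt_at_{a'}).
\end{equation}

We use two consequences of the braid relations. For a chain $(a_1,\dots,a_4)$, the product $t_{a_1}t_{a_2}t_{a_3}t_{a_4}$ sends $a_i$ to $a_{i+1}$ for $i\leq 3$. For a chain $(a_1,a_2,a_3)$, the product $t_{a_2}t_{a_1}t_{a_3}t_{a_2}$ exchanges $a_1$ and $a_3$. Hence the three factors of~\eqref{psi}, applied from right to left, act by
\[
   (a,d)\longmapsto(a',b)\longmapsto(b,a')\longmapsto(e,a).
\]
So $\psi t_a\psi^{-1}=t_e$ and $\psi t_d\psi^{-1}=t_a$.

Put $F=t_a^{2k}t_d^{-2k}$. The twists $t_a$, $t_d$ and $t_e$ commute, so
\[
   F\psi F^{-1}=F\,(\psi F^{-1}\psi^{-1})\,\psi
   =t_a^{2k}t_d^{-2k}\,t_e^{-2k}t_a^{2k}\,\psi
   =t_a^{4k}\,\tau_\alpha^{-2k}\,\psi .
\]
The left side is positive, being a conjugate of $\psi$. By Lemma~\ref{cofinal} we have $t_a^{4k}\leq\tau_\alpha^k$. Therefore $\tau_\alpha^{-k}\psi\geq 1$, which is (1).

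For (2), observe that all letters of~\eqref{psi} other than $t_b$ lie in $G_\alpha$. So
\[
   \psi=f_3\,t_b\,f_2\,t_b\,f_1\,t_b\,f_0,\qquad f_i\in G_\alpha .
\]
Each $f_i$ fixes all ends of $\alpha$. By Lemma~\ref{linked}, we have $t_b(q)<p+1$ and $t_b(p+1)<q+1$. Since all the maps are increasing, we obtain in turn
\[
   f_1t_bf_0(q)<p+1,\qquad f_2t_bf_1t_bf_0(q)<q+1,\qquad \psi(q)<f_3t_b(q)+1 .
\]
Take $J=f_3t_b(I)$. The pair $(I,J)$ is the image of $(I,t_b(I))$ under $f_3$, so it is linked, and the last inequality is (2).
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We first check that (a) and (b) imply the hypothesis. We have $c(\delta h^{-1})=1-c(h)$. A right-veering class has nonnegative coefficient, and a pseudo-Anosov class is right-veering if and only if its coefficient is positive~\cite[Proposition~3.1]{hkm1}. So in both cases $\delta h^{-1}$ is not right-veering.

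Now put $u=\delta^{-1}h$, and suppose that $u^{-1}$ is not right-veering. Then $u(y)>y$ for some end $y$. Since $u$ is increasing, $u(x)>x$ for every $x\in[y,u(y)]$. By Lemma~\ref{path}, we can take $x$ to be a nonseparating end. By Lemma~\ref{dense}, there is a linked pair $I=[p,q]$, $J=[p',q']$ inside $(x,u(x))$. Let $\alpha$ be the arc of $I$, and let $\psi$ be given by Proposition~\ref{absorb}. Then
\[
   \psi(q)<q'+1<u(x)+1=h(x)<h(p).
\]
Thus the span $h(I)$ lies wholly to the right of the span $\psi(I)$. By Proposition~\ref{transport}, there is $w\in G^+$ with $w\psi(I)=h(I)$. Hence
\[
   h=w\psi f\qquad\text{for some }f\in G_\alpha .
\]
By Lemma~\ref{cofinal}, choose $N\geq 0$ so that $\tau_\alpha^Nf$ is positive. For every $k\geq 0$ we have
\[
   h=w\cdot\bigl(\psi\,\tau_\alpha^{-k-N}\bigr)\cdot\tau_\alpha^k\cdot\bigl(\tau_\alpha^Nf\bigr).
\]
The second factor is positive by Proposition~\ref{absorb}, so all four factors are positive. This expresses $h$ as a product of at least $2k$ positive twists about nonseparating curves.

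A factorization into $m$ such twists defines an allowable Lefschetz fibration over the disk, whose total space has Euler characteristic $1-2g+m$. This total space is a Stein filling of the contact structure supported by $(S,h)$, see~\cite{lp,ao,giroux}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_neg}]
By~\eqref{twistbound}, we have $h(x)\geq x-n(h)$ for every end $x$. Iterating gives $c(h)\geq -n(h)$.

For the upper bound we first claim that, for any nonseparating ends $y<z$, some positive Dehn twist $t$ satisfies $t(z)>y+1$. By Lemma~\ref{dense}, there is a linked pair $([p,q],[p',q'])$ inside $(y,z)$. Then $([p',q'],[q,p+1])$ is also a linked pair. By Lemma~\ref{linked}, some positive twist $t$ sends $q'$ to $p+1$. Hence $t(z)>p+1>y+1$, as claimed.

Put $n=\lfloor 2-c(h)\rfloor\geq 1$ and $u=\delta^{n-1}h$. Then $c(u)>0$, so $u(x)>x$ for all $x\in\R$. Fix a nonseparating end $x_0$. By Lemma~\ref{dense}, there are nonseparating ends $x_0<x_1<\dots<x_n=u(x_0)$. Choose positive twists $t_i$ with $t_i(x_i)>x_{i-1}+1$, and put $w=t_1\cdots t_n$. Then $w(x_n)>x_0+n$, and so
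\[
   wh(x_0)=w(x_n)-(n-1)>x_0+1 .
\]
Thus $\delta(wh)^{-1}$ is not right-veering, and $wh$ is positive by Theorem~\ref{mainthm}. So $h=w^{-1}(wh)$ can be written with $n$ negative twists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_pow}]
If $h^n$ is positive, then it is right-veering and pseudo-Anosov. So $c(h)>0$, and $h$ is right-veering~\cite{hkm1}. Conversely, let $h$ be right-veering. Then $c(h)$ is a positive multiple of $1/m$, where $m$ is the number of prongs of the stable foliation at $\bd S$. The Euler--Poincar\'e formula gives $m\leq 4g-2$. Hence $c(h^n)\geq 1$ for $n\geq 4g-2$, and Theorem~\ref{mainthm} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_random}]
Let $h_n$ be the random word. We use the central limit theorem of M.~Bj\"orklund and T.~Hartnick~\cite{bh}: along a random walk with symmetric, finitely supported, generating distribution, the values of a nonzero homogeneous quasimorphism, divided by $\sqrt n$, converge in law to a centered Gaussian of positive variance. So the probabilities of $c(h_n)>1$ and of $c(h_n)\geq 0$ both tend to $1/2$. By Theorem~\ref{mainthm} and~\eqref{twistbound}, the probability that $h_n$ is positive lies between these two.
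\end{proof}

\section{Examples and a conjecture}

We first show that the inequality in Theorem~\ref{mainthm}~(a) must be strict.

\begin{prop}\label{sharp}
Let $S$ have genus $g\geq 2$ and connected boundary, and let $\alpha$ be a nonseparating arc. Then $c(\delta\tau_\alpha^{-k})=1$ for all $k$, and $\delta\tau_\alpha^{-k}$ is not positive for large $k$.
\end{prop}

\begin{proof}
The first assertion holds because $\tau_\alpha$ fixes the ends of $\alpha$.

Let $a$ and $a'$ be curves of $Z_\alpha$ which meet once. By Lemma~\ref{cofinal}, $\tau_\alpha^{k-2}\geq(t_at_{a'})^{12}$ for large $k$. Suppose that $\delta\tau_\alpha^{-k}$ is positive for such a $k$. Then
\[
   \delta=w\,(t_at_{a'})^{12}\,t_d^2t_e^2,
\]
where $w$ is a product of positive twists about nonseparating curves. Cap off $\bd S$ by a disk. The relation defines a Lefschetz fibration $X\to S^2$ of genus $g$ with a section $\sigma$ of square $-1$, and $X$ is symplectic~\cite{gs}. The factor $(t_at_{a'})^{12}$ shows that $X$ contains the complement of a regular fiber and a section in an elliptic $K3$ surface. Hence $b_2^+(X)\geq 2$.

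The last four vanishing cycles are disjoint, so their critical points can be placed in one fiber. In the capped surface these four curves are parallel, and the capping disk lies in the middle one of the three annuli between them. So this fiber contains a chain of three spheres $E_1,E_2,E_3$ of square $-2$, and $\sigma$ meets $E_2$. Blowing down $\sigma$, $E_2$ and $E_1$ in this order turns $E_3$ into an embedded sphere of square $0$. Thus $X$ contains a smoothly embedded sphere of square $0$ in the class $E_1+2E_2+E_3+2\sigma$. This class has intersection number $2$ with the fiber, so it has infinite order. Since $b_2^+(X)>1$, all Seiberg--Witten invariants of $X$ vanish~\cite{fs}. This contradicts the nonvanishing theorem of C.H.~Taubes~\cite{taubes} for symplectic manifolds.
\end{proof}

The other two hypotheses are needed for elementary reasons.

\begin{ex}[cf.~\cite{hkm2}]
Let $S$ have genus one and connected boundary, and let $a$ be a nonseparating curve. There is a homomorphism from the mapping class group to $\Z$ which sends every nonseparating twist to $1$ and $\delta$ to $12$. The class $\delta^kt_a^{-12k-1}$ has coefficient $k$ and image $-1$, so it is not positive.
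\end{ex}

\begin{ex}\label{ex_cap}
Let $S$ have positive genus and $n\geq 2$ boundary components, with boundary twists $\delta_1,\dots,\delta_n$. Let $a$ bound a pair of pants together with the first two components. The class $(\delta_1\cdots\delta_n)^kt_a^{-k-1}$ has coefficient $k$ at every component. Capping off all components except the first preserves positivity, and it sends this class to $\delta_1^{-1}$. So the class is not positive.
\end{ex}

Example~\ref{ex_cap} suggests what the hypothesis should be for a fibered link. For a nonempty set $A$ of components of $\bd S$, let $h_A$ be the class obtained from $h$ by capping off the components which are not in $A$.

\begin{conj}
For every compact, connected, oriented surface $S$ of genus at least two with nonempty boundary, there is a constant $C$ with the following property. If, for every nonempty $A$, all fractional Dehn twist coefficients of $h_A$ are greater than $C$, then $h$ is positive.
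\end{conj}

For connected boundary, Theorem~\ref{mainthm} and Proposition~\ref{sharp} show that the conjecture holds and that the least constant is $C=1$. Our proof does not extend as it stands, because the twists used in Proposition~\ref{transport} to move an arc at one boundary component are not controlled at the others.

\end{document}
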